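\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\begin{document}

\begin{center}
{\Large\bf Correlation Functions of All Orders\\ for Fractional BBGKY Equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The correlation functions $G_m$ of the fractional Liouville equation are estimated for $N$ initially independent particles with mean-field interaction. The forces are analytic and need not be Hamiltonian. For analytic initial distributions, the bound $C^m m!\,N^{1-m}$ is proved pointwise and in $L^1$, for all $m\le N$ and all finite times. An example shows that it is optimal in both $m$ and $N$, up to the value of $C$. A weak form holds for arbitrary initial measures. The term omitted when the BBGKY equations are truncated at an order proportional to $N$ is exponentially small in $N$. The results cover every fractional order $\alpha>0$, including the usual case $\alpha=1$.
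\end{abstract}

\section{Introduction}

Kinetic equations are obtained from the Liouville equation by discarding correlations between particles \cite{Bog}. For systems described by fractional powers of coordinates and momenta, Tarasov \cite{T} derived the Liouville equation and the first two BBGKY equations; see also \cite{T2,T3}. These equations are not closed. The fractional Vlasov equation is obtained in \cite{T} by postulating that the particles are statistically independent. To control this or any higher closure, one must estimate the $m$-particle correlation functions $G_m$. Bogoliubov's prediction for mean-field forces is $G_m=O(N^{1-m})$.

For $\alpha=1$ much is known. The Vlasov limit for smooth forces was proved in \cite{BH,Dob}. Paul, Pulvirenti and Simonella \cite{PPS} estimated correlations for quantum and jump models, whose hierarchies lose no derivatives. For Newton's equations with a smooth potential, Duerinckx \cite{D} proved the bound $C_mN^{1-m}$ in the negative Sobolev space $W^{-2(m-1),1}$. The growth of $C_m$ is not determined there, and the passage to strong norms by interpolation loses a small power of $N$. Khoury and Jabin \cite{KJ} recently studied correlations by a duality method. For particles with Brownian noise, bounds of order $N^{1-m}$ are proved in \cite{HCR,BD,Xie,DJ}. The constant in \cite{DJ}, for example, is doubly exponential in $m$. To our knowledge, constants of factorial size are available only in perturbative regimes, such as large diffusion \cite{Xie} or, in the Boltzmann--Grad scaling, short times \cite{BGSS}.

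In this paper we prove, without noise and without any smallness of the force or the time, that
\[
|G_m(t,z_1,\dots,z_m)|\le C^m\,m!\,N^{1-m}\prod_{i=1}^m M(z_i),\qquad 1\le m\le N,
\]
where $M$ is integrable, and $C$ and $M$ do not depend on $m$ or $N$ (Theorem 2). Compared with \cite{D}, the estimate is pointwise, its dependence on $m$ is optimal, and the system may be dissipative. The price is that the forces and the initial density must be analytic. Theorem 1 gives a weak version for arbitrary initial measures, including measures carried by fractals.

The estimates follow from the absence of zeros of Bogoliubov's generating functional in a ball whose radius does not depend on $N$. As in \cite{BH,Dob,D}, we regard the trajectories as functions of the empirical measure. We then integrate out the particles one at a time. This gives a discrete Hamilton--Jacobi equation, in the spirit of Brydges and Kennedy \cite{BK}, which we control on shrinking domains as Nirenberg and Nishida do \cite{Nir,Nis}. Other criteria for complex exponential averages of independent variables are given in \cite{Bar,Isa}. To obtain pointwise bounds, we prescribe the final points of a small fraction of the particles and the initial points of the others. The last step uses the standard induction for polymer models \cite{KP,Dob2}.

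Sec.~2 sets up the equations and the generating functional. Sec.~3 extends the characteristics to complex measures, and Sec.~4 proves the absence of zeros for a general class of averages. Secs.~5 and 6 treat arbitrary and analytic initial distributions. Sec.~7 applies the estimates to the BBGKY equations and shows that they are optimal. Sec.~8 summarizes the results and their limits.

\section{Fractional BBGKY Equations and Correlations}

\subsection{Equations in Fractional Variables}

Let one particle have $d$ coordinates and momenta in total. Replace each of them, say $x$, by $\operatorname{sgn}(x)|x|^\alpha/\Gamma(\alpha+1)$, and call the resulting point $z\in\R^d$. The fractional measure, which is the product of the factors $|x|^{\alpha-1}dx/\Gamma(\alpha)$, becomes $dz$. This substitution is the only place where $\alpha$ enters.

With binary forces of order $1/N$, the equations of motion of \cite{T} have the form
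\begin{equation}\label{ode}
\dot z_i=b(z_i)+\frac1N\sum_{j\ne i}w(z_i,z_j),\qquad i=1,\dots,N .
\end{equation}
Here $b$ contains the velocity and the external force, and $w/N$ is the pair force. No symmetry or divergence condition is imposed. Put $U=\{z\in\C^d:|\operatorname{Im}z|<1\}$. We always assume the following.

\medskip\noindent
(A) {\it The fields $b$ and $w$ are real for real arguments and holomorphic on $U$ and $U\times U$. There $\|\nabla b\|$, $|w|$, $\|\nabla_1w\|$ and $\|\nabla_2w\|$ are at most $L$.}

\medskip\noindent
A tube of any other width is reduced to $U$ by a dilation. Examples are trigonometric forces and the softened Coulomb force $x/(|x|^2+a^2)^{3/2}$, with or without linear friction.

The fractional Liouville equation with independent initial data is
\[
\partial_t\rho_N+\sum_{i=1}^N\dv_{z_i}(\dot z_i\,\rho_N)=0,\qquad \rho_N(0)=f^{\otimes N},
\]
where $f$ is a probability measure. Our $\rho_N$ is denoted by $\tilde\rho_N$ in \cite{T}. Integration over $N-m$ particles gives the BBGKY equations for the reduced distributions:
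\begin{multline}\label{bbgky}
\partial_t\rho_m+\sum_{i\le m}\dv_{z_i}\Bigl[\Bigl(b(z_i)+\frac1N\sum_{j\le m,\,j\ne i}w(z_i,z_j)\Bigr)\rho_m\Bigr]\\
=-\frac{N-m}{N}\sum_{i\le m}\dv_{z_i}\int w(z_i,z_{m+1})\,\rho_{m+1}\,dz_{m+1}.
\end{multline}

\subsection{Generating Functional}

Fix a time $t>0$. The correlation functions are defined by
\[
\rho_m(z_1,\dots,z_m)=\sum_{\pi}\prod_{I\in\pi}G_{|I|}(z_I),
\]
where $\pi$ runs over the partitions of $\{1,\dots,m\}$. Thus $G_1=\rho_1$ and $G_2=\rho_2-\rho_1\otimes\rho_1$.

Let $\varphi_1,\dots,\varphi_N$ be bounded functions. When the $\rho_m$ are continuous, we also allow complex measures against which they are integrable. For $S\subset\{1,\dots,N\}$ write $\varphi_S=\bigotimes_{j\in S}\varphi_j$ and $\lambda_S=\prod_{j\in S}\lambda_j$. Define the polynomial
\begin{equation}\label{B}
\B(\lambda)=\sum_S\lambda_S\langle\rho_{|S|},\varphi_S\rangle
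=\sum_{\mathcal I}\prod_{I\in\mathcal I}\lambda_I\langle G_{|I|},\varphi_I\rangle ,
\end{equation}
where $\mathcal I$ runs over all families of disjoint nonempty subsets, and $\B(0)=1$. If the $\varphi_j$ are functions, then
\[
\B(\lambda)=\mathbb E\prod_{j=1}^N\bigl(1+\lambda_j\varphi_j(z_j(t))\bigr).
\]
By (\ref{B}), the coefficient of $\lambda_I$ in the Taylor series of $\log\B$ is $\langle G_{|I|},\varphi_I\rangle$.

We say that a class of $\varphi$'s has {\it property} $Z(n,\theta)$ if the following holds for every choice of the $\varphi_j$ from this class. When $\lambda_j=0$ for $j>n$, the polynomial $\B$ has a holomorphic logarithm of modulus at most $2N$ on the polydisc $\max_j|\lambda_j|<\theta$.

Suppose this property holds, and let $\psi_1,\dots,\psi_m$ belong to the class, with $m\le n$. Choose $m$ disjoint groups of $k=\lfloor n/m\rfloor\ge n/(2m)$ indices in $\{1,\dots,n\}$. On the $i$-th group put $\varphi_j=\psi_i$ and $\lambda_j=s_i$, and put $\lambda_j=0$ elsewhere. The coefficient of $s_1\cdots s_m$ in $\log\B$ is $k^m\langle G_m,\psi_1\otimes\dots\otimes\psi_m\rangle$. Cauchy's inequality gives
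\begin{equation}\label{cauchy}
|\langle G_m,\psi_1\otimes\dots\otimes\psi_m\rangle|\le 2N\Bigl(\frac{2m}{\theta n}\Bigr)^m\le 2N\,m!\,\Bigl(\frac{2e}{\theta n}\Bigr)^m .
\end{equation}
It is therefore enough to prove $Z(n,\theta)$ with $\theta$ and $n/N$ bounded below.

\section{Characteristics for Complex Measures}

Let $Y=Y^0\sqcup Y^t$ be a measurable space of labels, with a measurable map $x:Y\to\R^d$. Put $\tau(y)=0$ on $Y^0$ and $\tau(y)=t$ on $Y^t$. The trajectory with label $y$ is required to pass through $x(y)$ at time $\tau(y)$. For a complex measure $\mu$ on $Y$, consider the equations
\begin{align}
Z(s,y)&=x(y)+\int_{\tau(y)}^sV(s',Z(s',y))\,ds',\qquad 0\le s\le t,\label{char}\\
V(s,z)&=b(z)-\frac1Nw(z,z)+\int w(z,Z(s,y'))\,\mu(dy').\notag
\end{align}
For an empirical measure $\mu_N=N^{-1}\sum_j\delta_{y_j}$, the paths $Z(\cdot,y_j)$ solve (\ref{ode}). We write $\|\mu\|$ for the total variation norm and $X_s$ for the flow of $b$. A locally bounded function of $\mu$ is called holomorphic if it is holomorphic on each complex line.

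Let $0<r\le e^{-36Lt}$. Let $\mu_0$ be a probability measure with $\mu_0(Y^t)\le r$, and let $\|\mu-\mu_0\|<r$. Then $\|\mu\|\le2$, $|\mu|(Y^t)\le2r$ and $\|\nabla V\|\le5L$. Put $\kappa=18L$ and introduce the norm
\[
\|Z\|_\omega=\sup_{s,y}\frac{|Z(s,y)|}{\omega(s,y)},\qquad
\omega(s,y)=\begin{cases}e^{\kappa s},&y\in Y^0,\\ e^{\kappa(2t-s)},&y\in Y^t.\end{cases}
\]
For both kinds of labels,
\[
e^{\kappa s}\le\omega(s,y)\le e^{2\kappa t}\le 1/r,\qquad
\Bigl|\int_{\tau(y)}^s\omega(s',y)\,ds'\Bigr|\le\frac{\omega(s,y)}{\kappa}.
\]
Take two families of paths $Z,\tilde Z$ in the convex set $U$. The corresponding integrands in (\ref{char}) differ by at most
\[
\bigl(5L\,\omega+2Le^{\kappa s}+2Lre^{2\kappa t}\bigr)\|Z-\tilde Z\|_\omega\le9L\,\omega\,\|Z-\tilde Z\|_\omega .
\]
Hence the right-hand side of (\ref{char}) has Lipschitz constant $1/2$ in this norm.

For $\mu=\mu_0$ and real paths, $|V-b|\le2L$. By Gronwall's inequality, every real solution satisfies
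\begin{equation}\label{near}
|Z(s,y)-X_{s-\tau(y)}(x(y))|\le2(e^{Lt}-1).
\end{equation}
The contraction principle, applied to real families at bounded distance from $X_{s-\tau(y)}(x(y))$, gives exactly one real solution $Z_0$.

Replacing $\mu_0$ by $\mu$ moves the image of $Z_0$ by at most $Lr/\kappa=r/18$. So the complex ball $\|Z-Z_0\|_\omega\le r/9$ is mapped into itself. In this ball $|Z-Z_0|\le1/9$, and the paths stay in $U$. The Picard iterates starting from $Z_0$ are holomorphic in $\mu$ and converge uniformly. The Lipschitz bound also shows that different admissible choices of $\mu_0$ give the same solution. We have proved the following.

\begin{lemma}
Let $r\le e^{-36Lt}$, and let $\mu_0$ be a probability measure with $\mu_0(Y^t)\le r$. Equation (\ref{char}) for $\mu_0$ has a unique real solution $Z_0$, and it satisfies (\ref{near}). For $\|\mu-\mu_0\|<r$ there is a solution with $|Z-Z_0|\le1/9$, which is holomorphic in $\mu$ and independent of the choice of $\mu_0$.
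\end{lemma}

\section{Average Values with Complex Weight}

Let $Y$ be the disjoint union of spaces $Y_1,\dots,Y_N$, one for each particle. For $0\le k\le N$, let $\mathcal P_k$ be the set of measures $N^{-1}\sum_{j>k}p_j$, where $p_j$ is any probability measure on $Y_j$. In particular $\mathcal P_N=\{0\}$. Let $O_k(a)$ be the open $a$-neighborhood of $\mathcal P_k$ among complex measures. This set is convex, and
\begin{equation}\label{shift}
\mu\in O_{k+1}(a),\ y\in Y_{k+1}\quad\Longrightarrow\quad\mu+\delta_y/N\in O_k(a).
\end{equation}

Let $0<r\le1$, and let $\Psi$ be holomorphic on $O_0(r)$. We assume that $\Psi$ is jointly measurable in the positions of any Dirac masses in its argument. This holds in our applications, where $\Psi$ is built from limits of Picard iterates. Let $\nu_j=\pi_j+\chi_j$, where $\pi_j$ is a probability measure on $Y_j$ and $\chi_j$ is a complex measure on $Y_j$ of total mass zero. Suppose that
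\begin{equation}\label{small}
|\Psi|\le r^2/1600,\qquad\|\chi_j\|\le r/400 .
\end{equation}
We shall show that the average
\begin{equation}\label{avg}
\int\exp\Bigl[N\Psi\Bigl(\frac1N\sum_{j=1}^N\delta_{y_j}\Bigr)\Bigr]\prod_{j=1}^N\nu_j(dy_j)
\end{equation}
does not vanish, although its exponent can be of order $N$.

\subsection{Elimination of One Particle}

Put
\[
\gamma=r/4,\qquad A=\gamma/100,\qquad\beta=3/100,\qquad r_k=\gamma(2-k/N).
\]
Primes denote derivatives with respect to the measure. Starting from $W_0=\Psi$, we construct holomorphic functions $W_k$ on $O_k(r_k)$ such that
\begin{equation}\label{ind}
\|W_k'\|\le A\ \text{ on }O_k(r_k),\qquad
\|W_k''\|\le\beta\sqrt{\frac{\gamma}{r_k-a}}\ \text{ on }O_k(a),\quad 0<a<r_k .
\end{equation}
By (\ref{small}), $|\Psi|\le\gamma^2/100$ on $O_0(4\gamma)$. Cauchy's inequality gives $\|W_0'\|\le A/2$ and $\|W_0''\|\le\beta/3$ on $O_0(2\gamma)$. Thus (\ref{ind}) holds for $k=0$.

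Suppose it holds up to the index $k$. For $\mu\in O_{k+1}(r_k)$ and $y\in Y_{k+1}$, define
\begin{gather*}
\overline W_k(\mu)=\int W_k(\mu+\delta_y/N)\,\pi_{k+1}(dy),\qquad
u(y)=N\bigl[W_k(\mu+\delta_y/N)-\overline W_k(\mu)\bigr],\\
R_k(\mu)=\Log\int e^u\,d\nu_{k+1},\qquad W_{k+1}=\overline W_k+R_k/N,
\end{gather*}
where $\Log$ is the principal branch. We check that $R_k$ is well defined.

By (\ref{shift}), convexity and $\|\delta_y-\delta_{y'}\|\le2$, we have $|u|\le2A\le1/200$. Therefore $|e^u|\le1.1$, $|e^u-1|\le2.1A$ and $|e^u-1-u|\le4A^2$. Also $\int u\,d\pi_{k+1}=0$ and $\|\chi_{k+1}\|\le A$. It follows that
\[
\Bigl|\int e^ud\nu_{k+1}-1\Bigr|
=\Bigl|\int(e^u-1-u)\,d\pi_{k+1}+\int(e^u-1)\,d\chi_{k+1}\Bigr|\le7A^2 .
\]
So $R_k$ is holomorphic, $|R_k|\le14A^2$, and
\begin{equation}\label{rec}
e^{NW_{k+1}(\mu)}=\int e^{NW_k(\mu+\delta_y/N)}\,\nu_{k+1}(dy).
\end{equation}

\subsection{Estimates of Derivatives}

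Let $\mu\in O_{k+1}(a)$ with $a<r_k$. Denote by $u'$ the derivative of $u$ in a direction of norm one. Then $\int u'\,d\pi_{k+1}=0$, and $|u'|\le2\beta\sqrt{\gamma/(r_k-a)}$ by (\ref{ind}). The derivative of $R_k$ in this direction is
\[
\Bigl[\int(e^u-1)u'\,d\pi_{k+1}+\int e^uu'\,d\chi_{k+1}\Bigr]\Big/\int e^u\,d\nu_{k+1}.
\]
The numerator is at most $3.2A\sup|u'|$ in modulus, and the denominator is at least $0.99$. Hence, on $O_{k+1}(a)$,
\begin{equation}\label{R}
\|R_k'\|\le7A\beta\sqrt{\frac{\gamma}{r_k-a}},\qquad
\|R_k''\|\le\frac{20A\beta\sqrt\gamma}{(r_k-a)^{3/2}} .
\end{equation}
The second bound is Cauchy's inequality applied to the first one on $O_{k+1}((a+r_k)/2)$.

By (\ref{shift}), the averaging $W_l\mapsto\overline W_l$ does not increase the supremum of any derivative at a fixed radius $a$. So the contributions of $R_0/N,\dots,R_k/N$ simply add up. Let $a\le r_{k+1}$ and $\Delta=r_{k+1}-a$. For $l\le k$ we have $r_l-a=\Delta+j\gamma/N$, where $j=k+1-l\ge1$. From (\ref{R}) we obtain, on $O_{k+1}(a)$,
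\[
\|W_{k+1}'\|\le\frac A2+\frac{7A\beta}{N}\sum_{j=1}^N\sqrt{\frac Nj}\le\frac A2+14A\beta\le A .
\]
If $\Delta>0$, we also obtain
\[
\|W_{k+1}''\|\le\frac\beta3+\frac{20A\beta\sqrt\gamma}{N}\sum_{j\ge1}\Bigl(\Delta+\frac{j\gamma}N\Bigr)^{-3/2}
\le\frac\beta3+0.4\,\beta\sqrt{\frac\gamma\Delta}\le\beta\sqrt{\frac\gamma\Delta},
\]
where the last step uses $\Delta\le2\gamma$. This completes the induction.

By (\ref{rec}), the average (\ref{avg}) equals $e^{NW_N(0)}$. Moreover $|W_N(0)|\le\gamma^2/100+14A^2\le1$. The construction uses only integrals and principal logarithms near $1$, so it preserves holomorphic dependence on parameters.

\begin{lemma}
Under conditions (\ref{small}), the average (\ref{avg}) equals $e^{NW}$ with $|W|\le1$. If $\Psi$ and the $\chi_j$ depend holomorphically on parameters, so does $W$.
\end{lemma}

\section{Correlations for Arbitrary Initial Distribution}

Let $f$ be any probability measure on $\R^d$. Take $Y_j=\{j\}\times\R^d$, with $x(j,z)=z$ and $Y^t=\emptyset$. Put $\nu_j=f$, $r=e^{-36Lt}$ and $\theta=r^2/6400$.

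Let the $\varphi_j$ be holomorphic on $U$ with $|\varphi_j|\le1$, and let $|\lambda_j|<\theta$. By Lemma 1, the function
\[
\Psi(\mu)=\sum_{j=1}^N\int_{Y_j}\Log\bigl(1+\lambda_j\varphi_j(Z(t,y))\bigr)\,\mu(dy)
\]
is holomorphic on $O_0(r)$. Since $|\Log(1+\zeta)|\le2|\zeta|$ for $|\zeta|\le1/2$, we have $|\Psi|\le2\theta\|\mu\|\le r^2/1600$. The average (\ref{avg}) is exactly $\B(\lambda)$. Lemma 2 gives property $Z(N,\theta)$, and (\ref{cauchy}) yields the first result.

\begin{theorem}
Assume (A), and let $f$ be any probability measure. There is an absolute constant $C_0$ such that, for $t>0$, $1\le m\le N$ and bounded holomorphic functions $\psi_i$ on $U$,
\[
|\langle G_m(t),\psi_1\otimes\dots\otimes\psi_m\rangle|\le(C_0e^{72Lt})^m\,m!\,N^{1-m}\prod_{i=1}^m\sup_U|\psi_i| .
\]
\end{theorem}

\section{Correlations for Analytic Initial Distribution}

For arbitrary $f$, the $G_m$ need not be functions. We now add a condition that holds, for example, for Gaussian densities.

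\medskip\noindent
(B) {\it The measure $f$ has a density that is holomorphic on $U$, and the function $f^*(z)=\sup_{\zeta\in\C^d,\,|\zeta|<1}|f(z+\zeta)|$ is integrable on $\R^d$.}

\subsection{Majorant}

Define
\[
M(z)=\sup\bigl\{|f(\zeta)|:\ |\operatorname{Im}\zeta|\le1/2,\ |\operatorname{Re}\zeta-X_{-t}(z)|\le2e^{Lt}\bigr\}.
\]
This function is continuous, and it is positive because $f$ is analytic and nonzero. Cover a ball of radius $2e^{Lt}$ by balls of radius $1/2$, and note that the Jacobian of $X_t$ is at most $e^{dLt}$. This gives $\|M\|_1\le C_de^{2dLt}\|f^*\|_1$.

The divergence of the vector field (\ref{ode}) is at most $2dLN$ in modulus. Also $|z_j(0)-X_{-t}(z_j(t))|\le e^{Lt}$. Therefore $\rho_N(t)\le e^{2dLtN}\prod_jM(z_j)$. By dominated convergence all the $\rho_m(t)$ are continuous, and
\begin{equation}\label{crude}
\rho_m(t)\le e^{KN}\prod_{j\le m}M(z_j),\qquad K=2dLt+\log\max(1,\|M\|_1).
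\end{equation}

\subsection{Formula for Reduced Distribution Functions}

From now on $r=e^{-46Lt}$. Let $\mu$ and $Z$ be as in Lemma 1. For $y\in Y^t$, let the matrix $\Xi(s,y)$ solve
\[
\partial_s\Xi=\nabla V(s,Z(s,y))\,\Xi,\qquad\Xi(t,y)=I .
\]
Then $\|\Xi^{\pm1}\|\le e^{5Lt}$. For $y\in Y$ and $y'\in Y^t$, let the matrix $H(s,y,y')$ vanish at $s=\tau(y)$ and solve
\begin{multline}\label{H}
\partial_sH(y,y')=\nabla V(Z(y))\,H(y,y')+\int\nabla_2w(Z(y),Z(y''))\,H(y'',y')\,\mu(dy'')\\
+\nabla_2w(Z(y),Z(y'))\,\Xi(y'),
\end{multline}
where the argument $s$ is omitted. In integral form, the linear part of (\ref{H}) has norm at most $1/2$ for $\|\cdot\|_\omega$, by the estimate of Sec.~3. The source term has norm at most $e^{5Lt}/18$. Hence $H$ is unique, holomorphic in $\mu$, and bounded by $e^{41Lt}/9$.

For $y,y'\in Y^t$ put $T(y,y')=\Xi(0,y)^{-1}H(0,y,y')$. Then $\|T\|\le1/(9r)$, so that $|\mu|(Y^t)\sup\|T\|\le1/2$. Define
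\begin{align*}
\ell(\mu)&=\sum_{k\ge1}\frac{(-1)^{k+1}}k\int_{(Y^t)^k}\operatorname{tr}\bigl[T(y_1,y_2)\cdots T(y_k,y_1)\bigr]\,\mu(dy_1)\cdots\mu(dy_k),\\
h(y,\mu)&=f(Z(0,y))\det\Xi(0,y),\qquad y\in Y^t .
\end{align*}
Both functions are holomorphic in $\mu$. By Lemma 1 and the definition of $M$,
\begin{equation}\label{lh}
|\ell|\le d,\qquad|h(y,\mu)|\le e^{5dLt}M(x(y)).
\end{equation}

Now let $S$ be a set of at most $rN$ particles. Prescribe the final points $\xi_j$ for $j\in S$ and the initial points for $j\notin S$. Let $y_1,\dots,y_N$ be the corresponding labels and $\mu_N$ their empirical measure. By Lemma 1, exactly one solution of (\ref{ode}) has these data. So, with the other initial points fixed, the smooth map $z_S(0)\mapsto z_S(t)$ is a bijection. Its derivative is invertible, because the homogeneous linearized problem has only the zero solution, by the same contraction estimate.

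Substitution into the linearized equations shows that
\[
\frac{\partial z_j(0)}{\partial\xi_l}=\delta_{jl}\,\Xi(0,y_j)+\frac1NH(0,y_j,y_l),\qquad j,l\in S .
\]
The block matrix $(T(y_j,y_l)/N)_{j,l\in S}$ has norm at most $1/2$. Expanding $\log\det$ in traces, we find that the Jacobian equals $e^{\ell(\mu_N)}\prod_{j\in S}\det\Xi(0,y_j)$, which is positive. The change of variables gives
\begin{equation}\label{rho}
\rho_{|S|}(t,\xi_S)=\int e^{\ell(\mu_N)}\prod_{j\in S}h(y_j,\mu_N)\prod_{j\notin S}f(dy_j).
\end{equation}
Both sides are continuous in $\xi_S$, so (\ref{rho}) holds at every point.

\subsection{Orders up to a Fraction of $N$}

Put $c=r^2/(3200d)$ and $n=\lfloor cN\rfloor$, and suppose that $n\ge1$. Then $d/N\le r^2/3200$. Fix points $\xi_1,\dots,\xi_n\in\R^d$.

Take the spaces $Y_j$ of Sec.~5. For $j\le n$, add to $Y_j$ two labels $y_j^+$ and $y_j^-$. Both belong to $Y^t$, and $x(y_j^\pm)=\xi_j$. Every $\mu_0\in\mathcal P_0$ satisfies $\mu_0(Y^t)\le n/N\le r$, so Lemma 1 applies on $O_0(r)$. With $\varepsilon=r/12800$ and $M_j=e^{5dLt}M(\xi_j)$, define
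\[
\Psi(\mu)=\frac{\ell(\mu)}N+\sum_{j\le n}\mu(\{y_j^+\})\Log\Bigl(1+\frac{\varepsilon\,h(y_j^+,\mu)}{M_j}\Bigr).
\]
By (\ref{lh}), $|\Psi|\le d/N+4\varepsilon r\le r^2/1600$. Take $\nu_j=f$ for $j>n$, and
\[
\nu_j=f+\sigma_j(\delta_{y_j^+}-\delta_{y_j^-}),\qquad|\sigma_j|<r/800,\qquad j\le n .
\]
Conditions (\ref{small}) are satisfied.

Expand the average (\ref{avg}) in powers of the $\sigma_j$. In an empirical measure, the labels $y_j^+$ and $y_j^-$ produce the same trajectories and the same $\ell$. They differ only by the factor $1+\varepsilon h/M_j$, which is present for $y_j^+$. Their difference therefore contributes the factor $\varepsilon h/M_j$. By (\ref{rho}), the average equals
\[
\sum_{S\subset\{1,\dots,n\}}\rho_{|S|}(t,\xi_S)\prod_{j\in S}\frac{\varepsilon\sigma_j}{M_j}.
\]
This is $\B(\lambda)$ for $\varphi_j=\delta_{\xi_j}/M(\xi_j)$ and $\lambda_j=\varepsilon e^{-5dLt}\sigma_j$. By Lemma 2, these normalized point masses have property $Z(n,\theta_1)$ with $\theta_1=\varepsilon re^{-5dLt}/800$. Since $n\ge cN/2$, inequality (\ref{cauchy}) gives
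\begin{equation}\label{part}
|G_m(t,\xi_1,\dots,\xi_m)|\le C_1^m\,m!\,N^{1-m}\prod_{i=1}^mM(\xi_i),\qquad m\le n,
\end{equation}
with $C_1=8e/(c\,\theta_1)$.

\subsection{All Orders}

Let the $\varphi_j$ be complex measures with $\int M\,d|\varphi_j|\le1$. Let $|\lambda_j|\le\theta_2=1/(8C_1)$. Put $g(I)=\lambda_I\langle G_{|I|},\varphi_I\rangle$ if $|I|\le n$, and $g(I)=0$ otherwise. The case $n=0$ is allowed here. By (\ref{part}), for each $j$,
\begin{equation}\label{kp}
\sum_{I\ni j}2^{|I|}|g(I)|\le\sum_{m\ge1}\binom{N-1}{m-1}m!\,N^{1-m}4^{-m}\le\sum_{m\ge1}m\,4^{-m}<1 .
\end{equation}

For $J\subset\{1,\dots,N\}$, let $\tilde\B_J$ be the sum of $\prod_{I\in\mathcal I}g(I)$ over the families $\mathcal I$ of disjoint nonempty subsets of $J$. For $j\in J$,
\[
\tilde\B_J=\tilde\B_{J\setminus\{j\}}+\sum_{I\subset J,\ I\ni j}g(I)\,\tilde\B_{J\setminus I}.
\]
We claim that $\tilde\B_J\ne0$ and $|\tilde\B_J/\tilde\B_{J\setminus\{j\}}-1|\le1/2$. If this holds for smaller sets, then $|\tilde\B_{J\setminus I}/\tilde\B_{J\setminus\{j\}}|\le2^{|I|-1}$, and (\ref{kp}) proves it for $J$. Adding the principal logarithms of $N$ such ratios, we see that $\tilde\B=\tilde\B_{\{1,\dots,N\}}$ has a holomorphic logarithm of modulus at most $N$. In particular $e^{-N}\le|\tilde\B|\le e^N$.

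By (\ref{B}), the polynomial $\B-\tilde\B$ contains only monomials of degree at least $n+1\ge cN$. By (\ref{crude}), $|\B|\le2^Ne^{KN}$ on the same polydisc. Put $\theta=\theta_2e^{-(K+4)/c}$. Schwarz's lemma along complex lines through the origin gives, for $\max_j|\lambda_j|\le\theta$,
\[
|\B-\tilde\B|\le2e^{(K+1)N}(\theta/\theta_2)^{cN}=2e^{-3N}\le\tfrac12|\tilde\B| .
\]
Hence $\log\tilde\B+\Log(\B/\tilde\B)$ is a holomorphic logarithm of $\B$, of modulus at most $N+1\le2N$.

The class $\int M\,d|\varphi|\le1$ thus has property $Z(N,\theta)$. It contains the measures $\delta_\xi/M(\xi)$, and also the measures $\varphi(z)\,dz/\|M\|_1$ with $|\varphi|\le1$. Using (\ref{cauchy}) and renaming the constants, we arrive at the main result.

\begin{theorem}
Assume (A) and (B), and let $t>0$. There are $C,\theta>0$, depending only on $d$ and on upper bounds for $Lt$ and $\|f^*\|_1$, such that for all $1\le m\le N$,
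\begin{align*}
|G_m(t,z_1,\dots,z_m)|&\le C^m\,m!\,N^{1-m}\prod_{i=1}^mM(z_i),\\
\|G_m(t)\|_{L^1}&\le C^m\,m!\,N^{1-m}.
\end{align*}
For all Borel functions with $\sup|\varphi_j|<\theta$, the average $\mathbb E\prod_j(1+\varphi_j(z_j(t)))$ is nonzero. More precisely, the class of Borel functions bounded by $1$ has property $Z(N,\theta)$.
\end{theorem}

\section{Truncation of Fractional BBGKY Equations}

\subsection{Omitted Term}

Assume (A) and (B). The first $m<N$ equations (\ref{bbgky}) become a closed system if $\rho_{m+1}$ is replaced by $\rho_{m+1}-G_{m+1}$, which is a polynomial in $\rho_1,\dots,\rho_m$. For $m=1$ this is the postulate of statistical independence, and it gives the fractional Vlasov equation of \cite{T}. The omitted term is $-\sum_{i\le m}\dv_{z_i}\mathcal J_i$, where
\[
\mathcal J_i=\frac{N-m}N\int w(z_i,z_{m+1})\,G_{m+1}\,dz_{m+1}.
\]
By Theorem 2, there is a constant $C'$, independent of $m$ and $N$, such that
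\begin{equation}\label{flux}
\sum_{i\le m}\|\mathcal J_i\|_{L^1}\le Lm\,\|G_{m+1}\|_{L^1}\le L\Bigl(\frac{C'm}N\Bigr)^m .
\end{equation}
For $m=\lfloor N/(eC')\rfloor\ge1$, the right-hand side is at most $Le^{-m}$. The exact distributions therefore satisfy this closed system up to a flux that is exponentially small in $N$.

\subsection{Fluctuations}

Let $\varphi$ be any real Borel function with $|\varphi|\le1$, and put $\Sigma=\sum_j\varphi(z_j(t))$. For example, $\Sigma$ may be the number of particles in a region of the fractional phase space. Apply Theorem 2 to $\varphi_j=e^{s\varphi}-1$. Then $\log\mathbb Ee^{s\Sigma}$ is holomorphic and of order $N$ in a disc $|s|<s_0$ that does not depend on $N$. Cauchy's inequality bounds the cumulants of all orders:
\[
|\kappa_m(\Sigma)|\le C^m\,m!\,N,\qquad m\ge1 .
\]
If the variance of $\Sigma$ is at least a constant times $N$, this is the Statulevi\v cius condition in its strongest form, the one satisfied by sums of bounded independent variables \cite{SS}.

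\subsection{Optimality}

Let $d=2$ and $z=(Q,P)$. Take $b=0$ and $w(z,z')=(0,\sin Q')$. With $\phi$ the standard Gaussian density, put
\[
f(Q,P)=\frac{\phi(P)}{2\pi}\int_{-\pi}^{\pi}\phi(Q-a)\,da .
\]
Conditions (A) and (B) hold, and
\[
P_i(t)=P_i(0)+\frac tN\sum_{j\ne i}\sin Q_j .
\]
For $m\ge2$, the integral of $P_1\cdots P_m$ against $G_m$ is the joint cumulant of $P_1(t),\dots,P_m(t)$. By multilinearity and independence, only the variables $Q_j$ with $j>m$ contribute. Therefore
\begin{equation}\label{exact}
\int P_1\cdots P_m\,G_m\,dz=(N-m)\,(t/N)^m\,\kappa_m(\sin Q).
\end{equation}

The variable $Q$ is uniform modulo $2\pi$. Hence
\[
\mathbb Ee^{s\sin Q}=I_0(s)=\prod_{k\ge1}(1+s^2/j_k^2),
\]
where the $j_k$ are the positive zeros of the Bessel function $J_0$, and $j_1<3$. For even $m$ it follows that
\[
|\kappa_m(\sin Q)|=2(m-1)!\sum_kj_k^{-m}\ge2(m-1)!\,3^{-m}.
\]
For even $m\le N/2$, the modulus of (\ref{exact}) is thus at least $(m-1)!\,(t/3)^mN^{1-m}$.

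On the other hand, $M$ has Gaussian decay in this example. By the Cauchy--Schwarz inequality and Theorem 2, the square of (\ref{exact}) is at most
\[
\|G_m\|_{L^1}\;C^m\,m!\,N^{1-m}\Bigl(\int P^2M\,dz\Bigr)^m .
\]
Comparing the two estimates, we obtain a constant $c_t>0$ such that
\[
\|G_m(t)\|_{L^1}\ge c_t^{\,m}\,m!\,N^{1-m}\qquad\text{for all even }m\le N/2 .
\]
So neither the power of $N$ nor the factorial in Theorem 2 can be improved.

\section{Conclusion}

The independence postulated in \cite{T} has been replaced by an estimate of all correlations. For analytic forces and analytic initial densities, $G_m$ is bounded by $C^mm!\,N^{1-m}$ times an integrable product majorant. The bound holds for every $m\le N$, every finite time and every fractional order, and it is optimal up to $C$. For arbitrary initial measures, the same bound holds against products of analytic observables. Both statements come from a zero-free ball for the generating functional.

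The results have three limits. Analyticity of the forces in the fractional variables is used throughout, so singular forces are not covered. The constants grow with time, so the kinetic time scale $t\sim N$ is not reached. Inequality (\ref{flux}) bounds the residual of the truncated equations, and we have not proved that the truncated system is stable.

\begin{thebibliography}{99}
\bibitem{Bog} N.N. Bogoliubov, {\it Problems of a Dynamical Theory in Statistical Physics} (Gostekhizdat, Moscow, 1946).
\bibitem{T} V.E. Tarasov, Fractional Liouville and BBGKI equations, J. Phys.: Conf. Ser. 7 (2005) 17--33.
\bibitem{T2} V.E. Tarasov, Fractional systems and fractional Bogoliubov hierarchy equations, arXiv:cond-mat/0505720.
\bibitem{T3} V.E. Tarasov, Transport equations from Liouville equations for fractional systems, Int. J. Mod. Phys. B 20 (2006) 341--354.
\bibitem{BH} W. Braun, K. Hepp, Commun. Math. Phys. 56 (1977) 101--113.
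\bibitem{Dob} R.L. Dobrushin, Vlasov equations, Funct. Anal. Appl. 13 (1979) 115--123.
\bibitem{PPS} T. Paul, M. Pulvirenti, S. Simonella, On the size of chaos in the mean field dynamics, Arch. Ration. Mech. Anal. 231 (2019) 285--317.
\bibitem{D} M. Duerinckx, On the size of chaos via Glauber calculus in the classical mean-field dynamics, Commun. Math. Phys. 382 (2021) 613--653.
\bibitem{KJ} N. Khoury, P.-E. Jabin, Quantitative estimates for mean-field limits and correlation functions through a duality framework, arXiv:2605.02058.
\bibitem{HCR} E. Hess-Childs, K. Rowan, Higher-order propagation of chaos in $L^2$ for interacting diffusions, arXiv:2310.09654.
\bibitem{BD} A. Bernou, M. Duerinckx, Uniform-in-time estimates on corrections to mean field for interacting Brownian particles, arXiv:2405.19306.
\bibitem{Xie} P. Xie, Uniform-in-time estimates on the size of chaos for interacting particle systems, arXiv:2411.15406.
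\bibitem{DJ} M. Duerinckx, P.-E. Jabin, Correlation estimates for Brownian particles with singular interactions, arXiv:2510.01507.
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations, Ann. of Math. 198 (2023) 1047--1201.
\bibitem{BK} D.C. Brydges, T. Kennedy, Mayer expansions and the Hamilton--Jacobi equation, J. Stat. Phys. 48 (1987) 19--49.
\bibitem{Nir} L. Nirenberg, An abstract form of the nonlinear Cauchy--Kowalewski theorem, J. Differential Geom. 6 (1972) 561--576.
\bibitem{Nis} T. Nishida, A note on a theorem of Nirenberg, J. Differential Geom. 12 (1977) 629--633.
\bibitem{Bar} A. Barvinok, On the zeros of partition functions with multi-spin interactions, arXiv:2406.04179.
\bibitem{Isa} M. Isaev, A tail bound for cumulant series for complex functions of independent random variables, arXiv:2508.16952.
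\bibitem{KP} R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. 103 (1986) 491--498.
\bibitem{Dob2} R.L. Dobrushin, Estimates of semi-invariants for the Ising model at low temperatures, Amer. Math. Soc. Transl. Ser. 2, 177 (1996) 59--81.
\bibitem{SS} L. Saulis, V.A. Statulevi\v cius, {\it Limit Theorems for Large Deviations} (Kluwer, Dordrecht, 1991).
\end{thebibliography}

\end{document}
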